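\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint,mathrsfs}
\usepackage[left=3.4cm,right=3.4cm,top=3.2cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{openquestion}[theorem]{Open Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\Nm}{\mathscr{N}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\sobo}{\mathrm{W}}
\newcommand{\hold}{\mathrm{C}}
\newcommand{\besov}{\mathrm{B}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\I}{\mathrm{i}}

\begin{document}

\title[Limiting Sobolev Inequalities with Boundary Conditions]{On Limiting Sobolev Inequalities\\ with Boundary Conditions}
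\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the linear boundary value problems of order $k$ on a smooth bounded domain that admit a $\sobo^{k-1,n/(n-1)}$-estimate for $\lebe^{1}$-data. This is the $\lebe^1$-endpoint of the Agmon-Douglis-Nirenberg theory. Besides ellipticity, cancellation and the Lopatinskii-Shapiro condition, exactly one further condition is needed, which we call boundary cancellation. As an application, we characterise the limiting Korn-Maxwell-Sobolev inequalities with boundary conditions.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Limiting inequalities on domains}
Elliptic systems with $\lebe^{1}$-data appear whenever sources concentrate on thin sets, as do currents in wires or dislocations in crystals. A model estimate is the limiting Korn-Maxwell-Sobolev inequality
\begin{align}\label{eq:KMS}
\|F\|_{\lebe^{3/2}(\Omega)}\leq c\big(\|A[F]\|_{\lebe^{3/2}(\Omega)}+\|\curl(F)\|_{\lebe^{1}(\Omega)}\big),\qquad F\in\hold_{c}^{\infty}(\Omega;\R^{3\times3}).
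\end{align}
By a theorem of \textsc{Gmeineder \& Spector} \cite{GS}, it holds for a linear map $A$ precisely if $u\mapsto A[\nabla u]$ is elliptic. Their paper also treats fields with free boundary values on a cube, for two particular maps $A$, and asks about other operators and domains. See \cite{CG,GLN,GLVS,GSch} for related and subsequent work.

Such estimates go back to \textsc{Bourgain \& Brezis} \cite{BB}, and away from the boundary they are well understood. Let $\A$ be a homogeneous operator of order $k$ on $\R^n$, $n\geq2$, from $V$ to $W$, with constant coefficients. \textsc{Van Schaftingen} \cite[Thm.~1.3]{VS} proved that
\begin{align}\label{eq:VS}
\|D^{k-1}u\|_{\lebe^{\frac{n}{n-1}}(\R^{n})}\leq c\|\A u\|_{\lebe^{1}(\R^{n})}\qquad\text{for all}\;u\in\hold_{c}^{\infty}(\R^{n};V)
\end{align}
if and only if the symbols $\A[\xi]$, $\xi\neq0$, are injective and their ranges have trivial intersection. \textsc{Hounie \& Picon} \cite{HP} gave local versions for variable coefficients. At the other extreme, when no boundary condition is imposed, the admissible operators were found by \textsc{Gmeineder \& Rai\c{t}\u{a}} \cite{GR} for balls and by \textsc{Gmeineder, Rai\c{t}\u{a} \& Van Schaftingen} \cite{GRVS} for half-spaces.

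Most boundary value problems lie between these extremes. For data in $\lebe^{s}$, $1<s<\infty$, they are covered by the theory of \textsc{Agmon, Douglis \& Nirenberg} \cite{ADN} and, for overdetermined systems, of \textsc{Solonnikov} \cite{Sol}. For $\lebe^{1}$-data there are results on particular systems, notably by \textsc{Brezis \& Van Schaftingen} \cite{BVS} on second order equations with solenoidal right-hand side and by \textsc{Xiang} \cite{Xiang} on the div-curl system. To the best of our knowledge, no characterisation for general boundary conditions has been available, even for constant coefficients on a half-space. The usual perturbation argument also breaks down: by \textsc{Ornstein}'s Non-Inequality \cite{Orn}, $\|\A u\|_{\lebe^1}$ does not control the top order errors caused by freezing coefficients or flattening the boundary. In this paper we give such a characterisation, for variable coefficients on smooth domains.

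\subsection{Cancellation at the boundary}
Throughout, $n\geq 2$,
\begin{align*}
p:=\frac{n}{n-1},
\end{align*}
and $\Omega\subset\R^{n}$ is open, bounded and connected, with $\hold^\infty$-boundary and \emph{inner} unit normal $\nu$. For $k\geq1$ we consider
\begin{align*}
\A=\sum_{|\alpha|\leq k}\A_{\alpha}(x)\partial^{\alpha},\qquad \B_{j}=\sum_{|\alpha|\leq j}\B_{j,\alpha}(x)\partial^{\alpha},\quad j=0,\dots,k-1,
\end{align*}
where $\A_{\alpha}\in\hold^{\infty}(\overline\Omega;\mathscr{L}(V;W))$ and $\B_{j,\alpha}\in\hold^{\infty}(\partial\Omega;\mathscr{L}(V;Z_{j}))$. Here $V,W,Z_j$ are finite dimensional real inner product spaces, and $Z_j=\{0\}$ is allowed. The principal symbols, formed with the terms $|\alpha|=k$ and $|\alpha|=j$, are denoted $\A[x,\zeta]$ and $\B_j[x,\zeta]$.

For $x\in\partial\Omega$ and $\xi\in\nu(x)^{\perp}\setminus\{0\}$, let $\K_{x,\xi}$ be the space of smooth $v\colon[0,\infty)\to V\otimes\mathbb{C}$ which decay exponentially with all derivatives and solve $\A[x,\I\xi+\nu(x)\partial_{t}]v=0$. For $v\in\K_{x,\xi}$ put
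\begin{align*}
\B_{x,\xi}v:=\big((\B_{j}[x,\I\xi+\nu(x)\partial_{t}]v)(0)\big)_{j=0,\dots,k-1}.
\end{align*}
We shall use the following four conditions.
\begin{itemize}
\item[(E)] \emph{Ellipticity:} $\A[x,\xi]$ is injective for all $x\in\overline\Omega$ and $\xi\in\R^{n}\setminus\{0\}$.
\item[(C)] \emph{Cancellation:} $\bigcap_{\xi\in\R^n\setminus\{0\}}\A[x,\xi](V)=\{0\}$ for all $x\in\overline\Omega$.
\item[(L)] \emph{Lopatinskii-Shapiro condition:} $\B_{x,\xi}$ is injective on $\K_{x,\xi}$ for all $x\in\partial\Omega$ and $\xi\in\nu(x)^{\perp}\setminus\{0\}$.
\item[(B)] \emph{Boundary cancellation:} for all $x\in\partial\Omega$,
\begin{align*}
\big(\{0\}\times\dots\times\{0\}\times Z_{k-1}\big)\cap\bigcap_{\xi\in\nu(x)^{\perp}\setminus\{0\}}\B_{x,\xi}(\K_{x,\xi})=\{0\}.
\end{align*}
\end{itemize}
The last one is new. It says that a Dirac mass cannot be prescribed as the boundary datum of order $k-1$. Finally, we call $(\B_j)_j$ \emph{normal} if each $\B_{j}[x,\nu(x)]$ has constant rank on $\partial\Omega$ and its range contains the ranges of all $\B_{j,\alpha}(x)$. For $k=1$ this just means that $\B_0$ has constant rank. We can now state the main result.

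\begin{theorem}[Limiting boundary estimates]\label{thm:main}
The following are equivalent:
\begin{enumerate}[\rm(a)]
\item Conditions {\rm(E)}, {\rm(C)}, {\rm(L)} and {\rm(B)} hold.
\item There exists $c>0$ such that for all $u\in\hold^{\infty}(\overline\Omega;V)$
\begin{align}\label{eq:main}
\begin{split}
\|u\|_{\sobo^{k-1,p}(\Omega)}\leq c\Big(&\|\A u\|_{\lebe^{1}(\Omega)}+\|\B_{k-1}u\|_{\lebe^{1}(\partial\Omega)}\\
&+\sum_{j=0}^{k-2}\|\B_{j}u\|_{\sobo^{k-1-j-\frac1p,p}(\partial\Omega)}+\|u\|_{\lebe^{1}(\Omega)}\Big).
\end{split}
\end{align}
\end{enumerate}
If $(\B_j)_j$ is normal, they are moreover equivalent to:
\begin{enumerate}[\rm(a)]\setcounter{enumi}{2}
\item There exists $c>0$ such that $\|u\|_{\sobo^{k-1,p}(\Omega)}\leq c(\|\A u\|_{\lebe^{1}(\Omega)}+\|u\|_{\lebe^{1}(\Omega)})$ for all $u\in\hold^{\infty}(\overline\Omega;V)$ with $\B_{0}u=0,\dots,\B_{k-1}u=0$ on $\partial\Omega$.
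\end{enumerate}
\end{theorem}

Condition (B) does not follow from the other three. For instance, the estimate for $\A=\nabla\Delta$ holds if $u=0$ or $\partial_{\nu}u=0$ on $\partial\Omega$, but it fails under the condition $\partial_{\nu}^{2}u=0$, which also satisfies (L).

The proof is given in Section~\ref{sec:main}. It bounds the mean oscillation of $D^{k-1}u$ by a maximal function that measures how far the data are from a \emph{single} Dirac mass. This maximal function maps all finite measures into $\lebe^{p}$, and the bound comes from a blow-up argument in which (C) and (B) rule out the remaining Dirac mass. Section~\ref{sec:KMS} applies the method to Korn-Maxwell-Sobolev inequalities, and the appendix proves the maximal inequality.

Several ideas are borrowed. That Dirac masses are the obstruction to limiting estimates on $\R^n$ is the message of \cite{VS,Sto1}. Deriving a priori estimates from Liouville theorems by blow-up follows \textsc{Simon} \cite{Simon}, and the use of sharp maximal functions follows \textsc{Iwaniec} \cite{Iw} and \textsc{Krylov} \cite{Kr}. The telescoping argument in the appendix is adapted from \textsc{Stolyarov}'s work on Maz'ya's $\Phi$-inequalities \cite{Sto2}.

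\section*{Notation}
We write $B(x,r)$ for open balls, $B_R:=B(0,R)$, and $(u)_E$ for the mean of $u$ over $E$. The extension by zero of a map $u$ on $\Omega$ is $\bar u$, the surface measure of $\partial\Omega$ is $\varsigma$, and $\|\mu\|$ is the total variation of a measure. We put $M_qf(x):=\sup_{r>0}(\fint_{B(x,r)}|f|^q)^{1/q}$ and $\K_{x,\xi}(0):=\{v(0)\colon v\in\K_{x,\xi}\}$. Coefficients are tacitly extended to $\hold_c^\infty(\R^n)$. The Fourier transform is normalised by $\widehat{\delta_0}=1$, and $\besov^m_{1,1}$ denotes the usual Besov spaces.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
\subsection{A Liouville theorem}\label{sec:liouville}
In this subsection $\A$ is a homogeneous elliptic operator of \emph{first order with constant coefficients}, $\nu$ is a unit vector and $H:=\{x\cdot\nu>0\}$. We write $x=x'+t\nu$ with $x'\in\nu^\perp$. For $\xi\in\nu^\perp\setminus\{0\}$, the space $\K_\xi$ consists of the decaying solutions of
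\begin{align*}
L_\xi v:=\A[\I\xi]v+\A[\nu]v'=0.
\end{align*}
Its dimension may jump with $\xi$, so we first represent $\K_\xi(0)$ as the kernel of a smooth matrix.

Fix a left inverse $\A[\nu]^\dagger$ of $\A[\nu]$, and put $S(\xi):=-\A[\nu]^\dagger\A[\I\xi]$ and $J(\xi)a:=(a,S(\xi)a)$. Every solution of $L_\xi v=0$ satisfies $v'=S(\xi)v$ and $L_\xi^*L_\xi v=0$. The latter equation can be written as $(v,v')'=G(\xi)(v,v')$, with $G$ polynomial in $\xi$. For $\tau\in\R$, the operator $L_\xi^*L_\xi$ acts on $e^{\I\tau t}a$ by the invertible matrix $\A[\xi+\tau\nu]^*\A[\xi+\tau\nu]$. Hence $G(\xi)$ has no eigenvalue in $\I\R$. Its spectral projections $P_\pm(\xi)$ for the right and left half-planes are thus smooth in $\xi$. Moreover, $e^{\mp tG(\xi)}P_\pm(\xi)$ and all its derivatives decay exponentially as $t\to\infty$, locally uniformly in $\xi\neq0$. We claim that
\begin{align}\label{eq:Gamma}
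\K_\xi(0)=\ker\Gamma(\xi),\qquad\Gamma(\xi)a:=\big(P_+(\xi)J(\xi)a,\;\A[\I\xi]a+\A[\nu]S(\xi)a\big).
\end{align}
The inclusion `$\subset$' is clear. Conversely, let $\Gamma(\xi)a=0$ and define $v$ by
\begin{align}\label{eq:solution}
(v,v')(t)=e^{tG(\xi)}P_-(\xi)J(\xi)a.
\end{align}
Then $v$ decays, $v(0)=a$, $L_\xi^*L_\xi v=0$ and $(L_\xi v)(0)=0$. Integration by parts gives $\int_0^\infty|L_\xi v|^2\dif t=0$, so $v\in\K_\xi$.

\begin{lemma}\label{lem:liouville}
Let $\D$ be a homogeneous first order operator from $V$ to $Z$ with constant coefficients, such that $\D[\nu]$ is injective on $\K_\xi(0)$ for all $\xi\in\nu^\perp\setminus\{0\}$. Suppose that $v\in\lebe^1_\loc(\R^n;V)$ vanishes outside $H$, that $\sup_{R\geq1}\fint_{B_R}|v|<\infty$, and that
\begin{align*}
\A v=0\;\;\text{in}\;H,\qquad\D v=e\delta_0\;\;\text{in}\;\R^n.
\end{align*}
Then $e\in\bigcap_{\xi}\D[\nu](\K_\xi(0))$. If $e=0$, then $v$ is constant in $H$.
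\end{lemma}
\begin{proof}
In $H$ we have $\partial_tv=S(-\I\nabla')v$. Hence, for every Schwartz function $\phi$ on $\nu^\perp$, the map $t\mapsto\int v(x',t)\phi(x')\dif x'$ has derivatives of all orders in $\lebe^1_\loc([0,\infty))$. By the growth assumption and the Sobolev inequality on $[t,t+1]$, it is bounded by $(1+t)^n$ times a fixed Schwartz seminorm of $\phi$. Thus $t\mapsto v(t)$ is a smooth curve of tempered distributions on $\nu^\perp$, up to $t=0$. Testing the second equation with $\phi(x')\chi(t/\varepsilon)$, where $\chi\in\hold_c^\infty(\R)$ and $\chi(0)=1$, and sending $\varepsilon\to0$ gives $\D[\nu]v(0)=e\delta_0$.

Let $\widehat v(t)$ be the Fourier transform in $x'$, viewed as a distribution on $\nu^\perp\setminus\{0\}$. Then $L_\xi\widehat v=0$, so $J\widehat v(t)=e^{tG}J\widehat v(0)$. Consequently
\begin{align*}
P_+J\widehat v(0)=e^{-tG}P_+J\widehat v(t)\to0\qquad\text{as}\;t\to\infty,
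\end{align*}
and we obtain
\begin{align}\label{eq:Theta}
\Theta\,\widehat v(0)=(0,e),\qquad\Theta(\xi):=(\Gamma(\xi),\D[\nu]).
\end{align}
By \eqref{eq:Gamma} and our hypothesis, $\Theta(\xi)$ is injective, so it has a smooth left inverse. Therefore $\widehat v(0)$ is a smooth function and \eqref{eq:Theta} holds pointwise. This is the first assertion.

If $e=0$, then $\widehat v(t)$ vanishes away from the origin for all $t$. So $v(t)$ is a polynomial in $x'$ of degree at most some $N$ independent of $t$. Then $\partial_t^{N+1}v=S(-\I\nabla')^{N+1}v=0$, and $v$ is a polynomial in $H$. Its averages are bounded, so it is constant.
\end{proof}

\subsection{First order systems}
Fix $1<q<p$ and put $\gamma:=1-n/q'\in(0,1)$, so that $\sobo^{1,q'}\hookrightarrow\hold^{0,\gamma}$. For a finite vector measure $\mu$ on $\R^n$ define
\begin{align}\label{eq:N}
\Nm\mu(x):=\sup_{r>0}\;\inf_{z\in\R^n}\;\frac{1}{r^{n-1}}\int_{B(x,r)}\Big(\frac{|y-z|}{r}\Big)^{\gamma}\dif|\mu|(y).
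\end{align}
Unlike the Riesz potential, $\Nm$ vanishes on Dirac masses. In the appendix we prove that
\begin{align}\label{eq:Nbound}
\|\Nm\mu\|_{\lebe^p(\R^n)}\leq c\|\mu\|\qquad\text{for every finite measure}\;\mu.
\end{align}
We also need the Fefferman-Stein inequality on domains; see \cite[Sec.~5]{DRS} for a stronger form.

\begin{lemma}\label{lem:FS}
For $u\in\lebe^p(\Omega;V)$, $x\in\Omega$ and $r>0$, let $\operatorname{osc}(u;x,r)$ be the mean of $|u-(u)_{\Omega\cap B(x,r)}|$ over $\Omega\cap B(x,r)$. Then
\begin{align*}
\|u-(u)_\Omega\|_{\lebe^p(\Omega)}\leq c(\Omega)\big\|\sup_{r>0}\operatorname{osc}(u;\cdot,r)\big\|_{\lebe^p(\Omega)}.
\end{align*}
\end{lemma}

The next proposition is the core of the paper. The boundary condition is encoded by letting a second operator $\D$ act on the extension by zero. As in the strong estimates of \cite{BB}, errors in $\sobo^{-1,p}$ are allowed.

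\begin{proposition}\label{prop:core}
Let $\A$ and $\D$ be first order operators with smooth coefficients from $V$ to $W$ and to $Z$, and let $Y\subset W$ and $Y'\subset Z$ be subspaces. Assume that
\begin{enumerate}[\rm(i)]
\item $\A$ satisfies {\rm(E)}, and $Y\cap\bigcap_{\xi\neq0}\A[x,\xi](V)=\{0\}$ for all $x\in\overline\Omega$;
\item for all $x\in\partial\Omega$, the map $\D[x,\nu(x)]$ is injective on each $\K_{x,\xi}(0)$, and
\begin{align*}
Y'\cap\bigcap_{\xi\in\nu(x)^\perp\setminus\{0\}}\D[x,\nu(x)](\K_{x,\xi}(0))=\{0\}.
\end{align*}
\end{enumerate}
Then there is $c>0$ with the following property. Let $u\in\lebe^p(\Omega;V)$ satisfy
\begin{align*}
\A u=\mu+T\;\;\text{in}\;\Omega,\qquad\D\bar u=\mu'+T'\;\;\text{in}\;\R^n,
\end{align*}
where $\mu,\mu'$ are finite measures on $\R^n$ with values in $Y$ and $Y'$, respectively, and $T,T'\in\sobo^{-1,p}(\R^n)$. Then
\begin{align*}
\|u\|_{\lebe^p(\Omega)}\leq c\big(\|\mu\|+\|\mu'\|+\|T\|_{\sobo^{-1,p}}+\|T'\|_{\sobo^{-1,p}}+\|u\|_{\lebe^1(\Omega)}\big).
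\end{align*}
\end{proposition}
\begin{proof}
Since $\lebe^q(\R^n)\hookrightarrow\sobo^{-1,p}(\R^n)$, terms of order zero have $\sobo^{-1,p}$-norm at most $c\|u\|_{\lebe^q}\leq\delta\|u\|_{\lebe^p}+c_\delta\|u\|_{\lebe^1}$ for any $\delta>0$. They can be moved into $T,T'$ and absorbed at the end. So we may assume that $\A u=\sum_i\partial_i(\A_iu)$ and $\D u=\sum_i\partial_i(\D_iu)$. Write $T=g_0+\sum_i\partial_ig_i$, and likewise $T'$. The vector $g$ of all these functions can be chosen with $\|g\|_{\lebe^p}\leq c(\|T\|_{\sobo^{-1,p}}+\|T'\|_{\sobo^{-1,p}})$.

We claim that for every $\varepsilon>0$ there is $m\in\mathbb{N}$, independent of $u,\mu,\mu',g$, such that
\begin{align}\label{eq:claim}
\operatorname{osc}(u;x,r)\leq\varepsilon M_q\bar u(x)+m\big(M_qg+\Nm\mu+\Nm\mu'\big)(x)
\end{align}
for all $x\in\Omega$ and $0<r\leq1/m$. This implies the proposition. Indeed, for $r>1/m$ we have $\operatorname{osc}(u;x,r)\leq cm^n\|u\|_{\lebe^1}$. By Lemma~\ref{lem:FS}, \eqref{eq:Nbound} and the $\lebe^p$-boundedness of $M_q$,
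\begin{align*}
\|u\|_{\lebe^p}\leq c\varepsilon\|u\|_{\lebe^p}+c_\varepsilon\big(\|g\|_{\lebe^p}+\|\mu\|+\|\mu'\|+\|u\|_{\lebe^1}\big),
\end{align*}
and it remains to take $\varepsilon$ small. We prove \eqref{eq:claim} by contradiction.

\emph{Step 1. Blow-up.} Suppose that, for some $\varepsilon>0$ and every $m$, \eqref{eq:claim} fails for data $u_m,\mu_m,\mu'_m,g^m$ at $x_m\in\Omega$ and $r_m\leq1/m$. Normalising $\operatorname{osc}(u_m;x_m,r_m)=1$, we have
\begin{align}\label{eq:small}
M_q\bar u_m(x_m)\leq\frac1\varepsilon,\qquad\big(M_qg^m+\Nm\mu_m+\Nm\mu_m'\big)(x_m)\leq\frac1m.
\end{align}
Put $v_m(y):=\bar u_m(x_m+r_my)$. Along a subsequence, $x_m\to x_0\in\overline\Omega$ and $v_m\rightharpoonup v$ in $\lebe^q_\loc(\R^n)$. We may also assume that the domains $(\Omega-x_m)/r_m$ converge locally to a set $H$ with $0\in\overline H$. Either $H=\R^n$, or $x_0\in\partial\Omega$ and $H$ is an open half-space with inner normal $\nu(x_0)$. The limit $v$ vanishes outside $H$, and $\fint_{B_R}|v|\leq1/\varepsilon$ for all $R$. Let $\A^0,\D^0$ be the principal parts frozen at $x_0$.

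In the rescaled equation for $v_m$, the measure $\mu_m$ is replaced by $\sigma_m(E):=r_m^{1-n}\mu_m(x_m+r_mE)$, and $\Nm\sigma_m(0)=\Nm\mu_m(x_m)\to0$. Fix $R\geq2$. There are $z_m\in\overline{B_R}$ with $\int_{B_R}|y-z_m|^\gamma\dif|\sigma_m|\to0$. With $e_m:=\sigma_m(B_R)\in Y$, Morrey's embedding yields $\sigma_m-e_m\delta_{z_m}\to0$ in $\sobo^{-1,q}(B_R)$. By \eqref{eq:small}, the rescaled $g^m$ tend to zero in $\lebe^q(B_R)$ and $(v_m)$ is bounded there. Since the rescaled coefficients converge uniformly on $B_R$, we conclude
\begin{align}\label{eq:limit}
\A^0v_m-e_m\delta_{z_m}\to0\qquad\text{in}\;\sobo^{-1,q}_\loc(H\cap B_R).
\end{align}

\emph{Step 2. No Dirac mass in the interior.} Pass to a subsequence with $z_m\to z$. If $z\notin H\cap B_R$, the Dirac masses in \eqref{eq:limit} eventually leave every compact subset of $H\cap B_R$. If $z\in H\cap B_R$, choose $\eta\in\hold_c^\infty(H\cap B_R)$ equal to $1$ near $z$. Testing \eqref{eq:limit} with $\eta$ shows that $e_m\to e$ for some $e\in Y$, and then $\A^0v=e\delta_z$ in $H\cap B_R$. By ellipticity, $v$ is smooth there except at $z$. Thus $\A^0(\eta v)=e\delta_z+h$ with $h\in\hold_c^\infty$. Taking Fourier transforms at $s\xi$ and letting $s\to\infty$, we find $e\in\A^0[\xi](V)$ for every $\xi\neq0$. So $e=0$ by (i).

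In both cases $\A^0v_m\to0$ in $\sobo^{-1,q}_\loc(H\cap B_R)$ along a subsequence. As $R$ was arbitrary, $\A^0v=0$ in $H$. Now take $R=2$ and apply the Mihlin estimate
\begin{align*}
\|w\|_{\lebe^q(\R^n)}\leq c\big(\|\A^0w\|_{\sobo^{-1,q}(\R^n)}+\|w\|_{\sobo^{-1,q}(\R^n)}\big)
\end{align*}
to $w=\eta(v_m-v)$, $\eta\in\hold_c^\infty(H\cap B_2)$. By Rellich's theorem, $v_m\to v$ in $\lebe^q_\loc(H\cap B_2)$. Together with the bound in $\lebe^q(B_2)$ this gives $v_m\to v$ in $\lebe^1(B_1)$. Hence $v$ has mean oscillation $1$ on $H\cap B_1$, and is not constant in $H$.

\emph{Step 3. No Dirac mass on the boundary.} If $H=\R^n$, then $\widehat v$ is supported at the origin. So $v$ is a polynomial with bounded averages and hence constant, a contradiction. Let $H$ be a half-space. We argue as for \eqref{eq:limit} with $\D$ and $\mu'_m$, this time in all of $B_R$. It follows that, in every ball $B_R$, the distribution $\D^0v$ is a single Dirac mass with coefficient in $Y'$, possibly zero. Therefore $\D^0v=e'\delta_{z'}$ in $\R^n$ with $e'\in Y'$. Since $v$ is smooth off $\partial H$, we may take $z'\in\partial H$. After a translation, Lemma~\ref{lem:liouville} and (ii) show that $e'=0$ and that $v$ is constant in $H$. This contradiction proves \eqref{eq:claim}.
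\end{proof}

\subsection{Operators of arbitrary order}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The associated first order system.} Assume (E), and let $U:=D^{k-1}u$, a map into the symmetric $V$-valued $(k-1)$-linear forms. Choose a homogeneous first order operator $\mathbf{A}_1$ such that $\mathbf{A}_1U$ is the principal part of $\A u$. Put
\begin{align*}
\mathbf{A}:=(\mathbf{A}_1,\curl),\qquad Y:=W\times\{0\},
\end{align*}
where $\curl$ is taken in one slot of $U$ and is omitted if $k=1$. The kernel of $\curl[\xi]$ consists of the forms $a\otimes\xi^{\otimes(k-1)}$. So $\mathbf{A}$ is elliptic and $Y\cap\operatorname{im}\mathbf{A}[x,\xi]=\A[x,\xi](V)\times\{0\}$.

Let $x\in\partial\Omega$, $\xi\in\nu^\perp\setminus\{0\}$ and $\zeta:=\I\xi+\nu\partial_t$. If $\curl[\zeta]\mathbf{U}=0$, then $\I|\xi|^2\mathbf{U}(a_1,a_2,\dots)=(\zeta\cdot a_1)\mathbf{U}(\xi,a_2,\dots)$. Iterating this identity, we see that the decaying solutions for $\mathbf{A}$ are exactly
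\begin{align}\label{eq:corr}
\mathbf{U}=v\otimes\zeta^{\otimes(k-1)},\quad v\in\K_{x,\xi},\qquad\text{where}\quad v=(\I|\xi|^2)^{1-k}\mathbf{U}(\xi,\dots,\xi)
\end{align}
and the derivatives in $\zeta$ act on $v$.

We next define $\mathbf{D}=(\mathbf{D}_0,\dots,\mathbf{D}_{k-1})$. Write the principal part of $\B_{k-1}u$ as $P_{k-1}(x)U$. As $\mathbf{A}[x,\nu]$ is injective, there is a smooth matrix $C$ with $C\mathbf{A}[x,\nu]=P_{k-1}$ on $\partial\Omega$. We put $\mathbf{D}_{k-1}:=C\mathbf{A}$. For $j\leq k-2$, take smooth vector fields $X_1,\dots,X_n$ which on $\partial\Omega$ are the tangential parts of the coordinate directions. Let $b_j$ be the vector of all $X_{i_1}\cdots X_{i_{k-2-j}}\B_ju$. Then
\begin{align*}
Db_j=P_j(x)U+R_ju
\end{align*}
with $R_j$ of order at most $k-2$. We put $\mathbf{D}_jU:=\curl(P_jU)$, the curl being taken row by row. For $\mathbf{U}$ as in \eqref{eq:corr},
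\begin{align}\label{eq:Dsymbol}
\begin{split}
\mathbf{D}_{k-1}[x,\nu]\mathbf{U}(0)&=(\B_{x,\xi}v)_{k-1},\\
\mathbf{D}_j[x,\nu]\mathbf{U}(0)&=(\I\xi)^{\otimes(k-2-j)}\otimes(\B_{x,\xi}v)_j\otimes(\nu\wedge\I\xi),\qquad j\leq k-2.
\end{split}
\end{align}

Ad (a)$\Rightarrow$(b). By the above, $\mathbf{A}$ and $\mathbf{D}$ satisfy the hypotheses of Proposition~\ref{prop:core} with $Y':=\{0\}\times\dots\times\{0\}\times Z_{k-1}$. Let $u\in\hold^\infty(\overline\Omega;V)$. Since $\curl U=0$, the measure $\mu:=\mathbf{1}_\Omega\mathbf{A}U$ has values in $Y$, and
\begin{align*}
\mathbf{D}_{k-1}\bar U=C\mu+(P_{k-1}U)\,\varsigma.
\end{align*}
We take this as the last component of $\mu'$. By the trace theorem for $\sobo^{1,1}(\Omega)$,
\begin{align*}
\|\mu\|+\|\mu'\|\leq c\big(\|\A u\|_{\lebe^1(\Omega)}+\|\B_{k-1}u\|_{\lebe^1(\partial\Omega)}+\|u\|_{\sobo^{k-1,1}(\Omega)}\big).
\end{align*}
For $j\leq k-2$, the trace of $b_j$ consists of tangential derivatives of $\B_ju$. Hence there is $\widetilde b_j$ with the same trace and $\|\widetilde b_j\|_{\sobo^{1,p}(\Omega)}\leq c\|\B_ju\|_{\sobo^{k-1-j-1/p,p}(\partial\Omega)}$. As $b_j-\widetilde b_j\in\sobo_0^{1,p}(\Omega)$, the field $\mathbf{1}_\Omega D(b_j-\widetilde b_j)$ is a gradient on $\R^n$. Therefore
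\begin{align*}
\mathbf{D}_j\bar U=\curl\big(\mathbf{1}_\Omega(D\widetilde b_j-R_ju)\big),
\end{align*}
which has $\sobo^{-1,p}$-norm at most $c(\|\widetilde b_j\|_{\sobo^{1,p}}+\|u\|_{\sobo^{k-1,1}})$. These distributions make up $T'$, and $T=0$. Proposition~\ref{prop:core} and the Sobolev inequality now give \eqref{eq:main} with $\|u\|_{\sobo^{k-1,1}(\Omega)}$ in place of $\|u\|_{\lebe^1(\Omega)}$.

Finally, a left parametrix of $\A$ has order $-k$, so its derivatives up to order $k-1$ are locally bounded on $\lebe^1$. For $\Omega'\Subset\Omega$, this and H\"older's inequality give
\begin{align*}
\|u\|_{\sobo^{k-1,1}(\Omega)}\leq c|\Omega\setminus\Omega'|^{\frac1n}\|u\|_{\sobo^{k-1,p}(\Omega)}+c_{\Omega'}\big(\|\A u\|_{\lebe^1(\Omega)}+\|u\|_{\lebe^1(\Omega)}\big).
\end{align*}
Choosing $|\Omega\setminus\Omega'|$ small proves (b). Clearly, (b) implies (c).

Ad (b)$\Rightarrow$(a) and (c)$\Rightarrow$(a). Let $\mathscr{X}_j:=\besov^{k-1-j}_{1,1}$ for $j\leq k-2$ and $\mathscr{X}_{k-1}:=\lebe^1$. We first show that either assumption yields
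\begin{align}\label{eq:weak}
\|u\|_{\sobo^{k-1,p}(\Omega)}\leq c\Big(\|\A u\|_{\lebe^1(\Omega)}+\sum_{j=0}^{k-1}\|\B_ju\|_{\mathscr{X}_j(\partial\Omega)}+\|u\|_{\lebe^1(\Omega)}\Big)
\end{align}
for all $u\in\hold^\infty(\overline\Omega;V)$. Under (b), this follows from $\besov^m_{1,1}(\partial\Omega)\hookrightarrow\sobo^{m-1/p,p}(\partial\Omega)$, $m\geq1$.

Under (c), write $\B_j=\B_j[\cdot,\nu]\partial_\nu^j+\sum_{l<j}\mathbb{T}_{jl}\partial_\nu^l$, with $\mathbb{T}_{jl}$ tangential of order at most $j-l$. By normality we can successively solve
\begin{align*}
\B_j[\cdot,\nu]h_j=\B_ju-\sum_{l<j}\mathbb{T}_{jl}h_l
\end{align*}
for smooth $h_j$ with $\sum_j\|h_j\|_{\mathscr{X}_j}\leq c\sum_j\|\B_ju\|_{\mathscr{X}_j}$. By the trace theorem of \textsc{Gagliardo} and \textsc{Uspenskii} \cite{Ga,Us} (see also \cite{MR}), $u\mapsto(\partial_\nu^ju)_{j\leq k-1}$ maps $\sobo^{k,1}(\Omega)$ onto $\prod_j\mathscr{X}_j(\partial\Omega)$, with kernel $\sobo_0^{k,1}(\Omega)$. So there is $\widetilde u$ with $\partial^j_\nu\widetilde u=h_j$ and $\|\widetilde u\|_{\sobo^{k,1}}\leq c\sum_j\|h_j\|_{\mathscr{X}_j}$. It differs from a smooth map by an element of $\sobo_0^{k,1}$, so by density we may take it smooth. Applying (c) to $u-\widetilde u$ gives \eqref{eq:weak}.

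Now fix $x_0\in\partial\Omega$, put $\nu:=\nu(x_0)$ and $H:=\{y\cdot\nu>0\}$, and let $\A^0,\B^0_j$ be the principal parts at $x_0$. Let $\Phi$ be a chart mapping $\Omega$ locally onto $H$, with $\Phi(x_0)=0$ and $D\Phi(x_0)=\mathrm{Id}$. For $w\in\hold_c^\infty(\overline H;V)$ we insert $u=\varepsilon^{k-n}w(\Phi/\varepsilon)$ into \eqref{eq:weak} and let $\varepsilon\to0$. All terms of lower order disappear, and we obtain
\begin{align}\label{eq:model}
\|D^{k-1}w\|_{\lebe^p(H)}\leq c\Big(\|\A^0w\|_{\lebe^1(H)}+\sum_{j=0}^{k-1}\|\B^0_jw\|_{\mathscr{X}_j(\partial H)}\Big).
\end{align}
By density this extends to complex-valued Schwartz maps on $\overline H$. Taking $w$ supported in $H$ and translating, we get \eqref{eq:VS} for $\A^0$. The same scaling gives \eqref{eq:VS} at interior points. Hence (E) and (C) follow from the theorem of \textsc{Van Schaftingen} stated there.

Suppose that (L) fails at $x_0$, so that $\B_{x_0,\xi}v=0$ for some $0\neq v\in\K_{x_0,\xi}$. Let $0\neq\eta\in\hold_c^\infty(\partial H)$ and $w:=\eta(x')e^{\I\lambda\xi\cdot x'}v(\lambda t)$. As $\lambda\to\infty$, the left-hand side of \eqref{eq:model} is at least a positive multiple of $\lambda^{k-1-1/p}$. On the right only terms containing a derivative of $\eta$ survive, so it is $O(\lambda^{k-2})$. This is impossible because $p>1$.

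Suppose finally that (B) fails at $x_0$. Then there are $0\neq z\in Z_{k-1}$ and, for each $\xi$, a $v_\xi\in\K_{x_0,\xi}$ with $\B_{x_0,\xi}v_\xi=(0,\dots,0,z)$. By (L), $v_\xi$ is unique. Let $\mathbf{U}_\xi$ correspond to $v_\xi$ via \eqref{eq:corr}. By \eqref{eq:Dsymbol}, $\mathbf{U}_\xi(0)$ solves the injective smooth system \eqref{eq:Theta}, formed with $\mathbf{A}$ and $\mathbf{D}$ at $x_0$ and $e=(0,\dots,0,z)$. In view of \eqref{eq:solution}, $\mathbf{U}_\xi(t)$ and $v_\xi(t)$ are thus smooth in $(\xi,t)$ and decay exponentially with all derivatives, locally uniformly in $\xi\neq0$. Uniqueness gives $\mathbf{U}_{\lambda\xi}(t)=\mathbf{U}_\xi(\lambda t)$ for $\lambda>0$, whence $|\mathbf{U}_\xi(t)|\leq ce^{-|\xi|t/c}$.

Pick $\chi\in\hold_c^\infty(\nu^\perp)$ equal to $1$ near the origin, and define the Schwartz maps
\begin{align*}
w_R(x',t):=\int_{\nu^\perp}e^{\I\xi\cdot x'}\big(\chi(\xi/R)-\chi(R\xi)\big)v_\xi(t)\dif\xi.
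\end{align*}
Then $\A^0w_R=0$ and $\B_j^0w_R=0$ for $j\leq k-2$, while $\|\B^0_{k-1}w_R\|_{\lebe^1(\partial H)}\leq2|z|\|\widehat\chi\|_{\lebe^1}$. As $R\to\infty$, $D^{k-1}w_R$ converges pointwise in $H$ to $\int e^{\I\xi\cdot x'}\mathbf{U}_\xi(t)\dif\xi$. By \eqref{eq:model} and Fatou's lemma, this limit belongs to $\lebe^p(H)$. But it is non-zero and homogeneous of degree $1-n=-n/p$, a contradiction. Hence (B) holds, and the theorem is proved.
\end{proof}

\subsection{Some particular boundary conditions}
We illustrate the four conditions with some examples.

\emph{No boundary conditions.} If all $Z_j=\{0\}$, then (B) is void and (L) says that $\K_{x,\xi}=\{0\}$. This is the boundary ellipticity of \cite{GRVS}, now for variable coefficients.

\emph{Full Dirichlet data.} If $\B_j=\partial_\nu^j$ for all $j$, then (L) follows from (E), and (B) from (E) and (C). Indeed, let $v\in\K_{x,\xi}$ have Cauchy data $(0,\dots,0,z)$. Its extension by zero solves the model equation on $\R$ with right-hand side $\A[x,\nu]z\,\delta_0$. Taking Fourier transforms, $\A[x,\nu]z\in\A[x,\xi+\tau\nu](V)$ for all $\tau\in\R$. If this holds for all $\xi$, then $z=0$.

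\emph{Independence of} (B). The operator $\A=\nabla\Delta$ on scalar functions satisfies (E) and (C), with $k=3$ and $\K_{x,\xi}=\mathbb{C}e^{-|\xi|t}$. Each single condition $\partial_\nu^ju=0$, $j\in\{0,1,2\}$, is normal and satisfies (L). Condition (B) is void for $j\leq1$ and fails for $j=2$, which gives the example from the introduction.

\emph{Partial cancellation.} Proposition~\ref{prop:core} also covers systems in which only some equations carry $\lebe^1$-data. Let $n=3$, $\A=(\curl,\di)$, $Y=\R^3\times\{0\}$, $\D=\curl$ and $Y'=\R^3$. Then $\K_{x,\xi}(0)=\mathbb{C}(\I\xi-|\xi|\nu)$, and $\D[\nu]$ maps this line onto $\mathbb{C}(\nu\times\xi)$. We obtain a boundary form of the div-curl estimate of \cite{BB}, \emph{cf.}~\cite{Xiang}: for $u\in\hold^\infty(\overline\Omega;\R^3)$,
\begin{align*}
\|u\|_{\lebe^{3/2}(\Omega)}\leq c\big(\|\curl u\|_{\lebe^1(\Omega)}+\|\nu\times u\|_{\lebe^1(\partial\Omega)}+\|\di u\|_{\sobo^{-1,3/2}(\Omega)}+\|u\|_{\lebe^1(\Omega)}\big).
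\end{align*}

\section{Korn-Maxwell-Sobolev inequalities with boundary conditions}\label{sec:KMS}
We now return to \eqref{eq:KMS}, and replace the curl by any first order operator $\mathbb{L}$ from $V$ to $W$ with smooth coefficients. The natural trace associated with $\mathbb{L}$ is $\mathbb{L}[\cdot,\nu]F$, and we allow an arbitrary part of it to be prescribed.

\begin{theorem}[Korn-Maxwell-Sobolev with boundary terms]\label{thm:KMS}
Let $A\in\mathscr{L}(V;\R^N)$ and $C\in\hold^\infty(\partial\Omega;\mathscr{L}(W;Z))$. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item The operators $\mathbb{L}$ and $\B_0:=C\,\mathbb{L}[\cdot,\nu]$, restricted to maps with values in $\ker A$, satisfy {\rm(E)}, {\rm(C)}, {\rm(L)} and {\rm(B)}.
\item There exists $c>0$ such that for all $F\in\hold^\infty(\overline\Omega;V)$
\begin{align*}
\|F\|_{\lebe^p(\Omega)}\leq c\big(\|A[F]\|_{\lebe^p(\Omega)}+\|\mathbb{L}F\|_{\lebe^1(\Omega)}+\|\B_0F\|_{\lebe^1(\partial\Omega)}+\|F\|_{\lebe^1(\Omega)}\big).
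\end{align*}
\end{enumerate}
\end{theorem}
\begin{proof}
Ad (b)$\Rightarrow$(a). Restrict to $\ker A$-valued maps and apply Theorem~\ref{thm:main} with $k=1$.

Ad (a)$\Rightarrow$(b). Split $F=u+G$ orthogonally, with $u$ valued in $\ker A$. Then $|G|\leq c|A[F]|$, and
\begin{align*}
\mathbb{L}u&=\mathbb{L}F-\mathbb{L}\bar G&&\text{in}\;\Omega,\\
C\,\mathbb{L}\bar u&=\mathbf{1}_\Omega C\,\mathbb{L}F+(\B_0F)\,\varsigma-C\,\mathbb{L}\bar G&&\text{in}\;\R^n.
\end{align*}
The terms containing $\bar G$ have $\sobo^{-1,p}$-norm at most $c\|A[F]\|_{\lebe^p(\Omega)}$. Proposition~\ref{prop:core}, applied on $\ker A$ with $\A=\mathbb{L}$, $\D=C\,\mathbb{L}$, $Y=W$ and $Y'=Z$, now gives (b).
\end{proof}

Let us make this explicit for $n=3$, $V=\R^{3\times3}$ and $\mathbb{L}=\curl$. Condition (C) is then automatic, and (E) means that $\A u:=A[\nabla u]$ is elliptic. The decaying solutions are $F=v\otimes\I\xi+v'\otimes\nu$, where $v$ is a decaying solution for $\A$. The boundary operator sends such an $F$ to $C[v(0)\otimes(\nu\times\I\xi)]$.

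For $C=\mathrm{Id}$, both (L) and (B) hold, so ellipticity alone is necessary and sufficient. For $C=0$, there must be no non-zero decaying solution. Since $\nu$ attains every direction, this means that $\A[\zeta]$ is injective for all $\zeta\in\mathbb{C}^3\setminus\{0\}$. This is the $\mathbb{C}$-ellipticity suggested in \cite[Open Question~3.4]{GS}.

In between, (B) is decisive. Let $A[F]=(\operatorname{tr}F,F-F^\top)$. Then the initial values of the decaying solutions are the multiples of $\zeta\otimes\zeta$, where $\zeta=\I\xi-|\xi|\nu$. Consider the boundary operators
\begin{align*}
F\mapsto\nu\times(F^\top\nu)\qquad\text{and}\qquad F\mapsto\operatorname{tr}F-F\nu\cdot\nu.
\end{align*}
Both depend only on the tangential trace of $F$. They send $\zeta\otimes\zeta$ to $-\I|\xi|\,\nu\times\xi$ and $-|\xi|^2$, respectively, so both satisfy (L). The first satisfies (B), and the inequality holds. The second does not, and by Theorem~\ref{thm:main}\,(c) the inequality fails even for fields that satisfy the homogeneous boundary condition.

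Two natural questions are not answered by our arguments.

\begin{openquestion}[On finer scales and rougher domains]
{\rm(a)} On $\R^n$, the space $\lebe^p$ in \eqref{eq:VS} can be improved to the Lorentz space $\lebe^{p,1}$, see \cite{Sto1}. Do {\rm(E)}, {\rm(C)}, {\rm(L)} and {\rm(B)} imply the same improvement in Theorem~\ref{thm:main}\,{\rm(c)}?

{\rm(b)} On Lipschitz domains, blow-ups need not be half-spaces. What replaces {\rm(L)} and {\rm(B)} at edges and corners?
\end{openquestion}

\section*{Appendix}
It remains to prove \eqref{eq:Nbound}. The argument is a variant of the energy increment estimate in \cite{Sto2}.

\begin{lemma}
For every $\gamma>0$ there is $c=c(n,\gamma)$ such that the function $\Nm\mu$ from \eqref{eq:N} satisfies $\|\Nm\mu\|_{\lebe^p(\R^n)}\leq c\|\mu\|$ for all finite measures $\mu$.
\end{lemma}
\begin{proof}
We may assume that $\mu\geq0$. For a cube $Q$ of side length $\ell(Q)$ put
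\begin{align*}
\beta(Q):=\inf_{z\in\R^n}\int_Q\Big(\frac{|y-z|}{\ell(Q)}\Big)^\gamma\dif\mu(y).
\end{align*}
By the one-third trick, there are finitely many dyadic systems such that every ball lies in a cube of comparable size from one of them. Hence $(\Nm\mu)^p\leq c\sum_Q\ell(Q)^{(1-n)p}\beta(Q)^p\mathbf{1}_Q$, the sum running over all these systems. Since $(n-1)p=n$, it suffices to prove $\sum_Q\beta(Q)^p\leq c\|\mu\|^p$ for one dyadic system.

For each $Q$ choose a child $Q^{(1)}$ of maximal measure, and put $\lambda(Q):=\mu(Q\setminus Q^{(1)})$. Then $a:=\mu(Q^{(1)})\geq2^{-n}\lambda(Q)$. The function $a\mapsto(a+\lambda)^p-a^p-\lambda^p$ is increasing, and it is positive for $a,\lambda>0$. By homogeneity,
\begin{align*}
\lambda(Q)^p\leq c\big(\mu(Q)^p-a^p-\lambda(Q)^p\big)\leq c\Big(\mu(Q)^p-\sum_{Q'\,\text{child of}\;Q}\mu(Q')^p\Big).
\end{align*}
Summation over all $Q$ telescopes over the generations, and gives $\sum_Q\lambda(Q)^p\leq c\|\mu\|^p$.

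Now let $Q^{(0)}:=Q$ and $Q^{(i+1)}:=(Q^{(i)})^{(1)}$, and let $z$ be the common point of the closures of these cubes. Splitting $Q\setminus\{z\}$ along the sets $Q^{(i)}\setminus Q^{(i+1)}$, we get
\begin{align*}
\beta(Q)\leq c\sum_{i\geq0}2^{-i\gamma}\lambda(Q^{(i)}).
\end{align*}
For each $i$, the map $Q\mapsto Q^{(i)}$ is injective. Minkowski's inequality therefore yields $\sum_Q\beta(Q)^p\leq c\sum_Q\lambda(Q)^p\leq c\|\mu\|^p$, as required.
\end{proof}

\end{document}
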